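# Long-memory Gaussian time series: white noise equivalence and the limit experiment of an unknown pole

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cohen, Gamboa, Lacaux and Loubes proved local asymptotic normality (LAN) for parametric Gaussian series whose spectral density has a power singularity. We prove a global, nonparametric theorem. If the singular frequencies are known, the series is asymptotically equivalent, in Le Cam's sense, to observing the log-spectral density in white noise. The memory parameters and the short-memory component are unknown, and the smoothness threshold 1/2 is sharp. If the frequency of a pole is unknown, this equivalence fails. In that case we identify the non-Gaussian limit of the likelihood ratio, the limit law of the exact maximum likelihood estimator of the pole, and the exact asymptotic minimax risk.

## 1. Results

Spectral densities are even and $2\pi$-periodic. Let $dm=dx/\pi$ on $[0,\pi]$, and let $\|\cdot\|_p$ be the norm of $L^p(m)$. Put
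$$\Sigma_n(f)=\Big(\int\cos((s-t)x)f(x)\,dm\Big)_{1\le s,t\le n}.$$
Let $I_j=(\pi(j-1)/n,\pi j/n]$, with midpoint $x_j$, and let $\bar u_j$ be the average of a function $u$ over $I_j$. We compare three experiments, indexed by $f$ in a class $\mathcal F$:

- $\mathcal E_n$: observe $X\sim N(0,\Sigma_n(f))$.
- $\mathcal S_n$: observe independent variables with laws $N\big(0,\exp\overline{(\log f)}_j\big)$, $1\le j\le n$.
- $\mathcal G_n$: observe $dY(x)=\log f(x)\,dx+\sqrt{2\pi/n}\,dB(x)$ on $[0,\pi]$, where $B$ is a Brownian motion.

Le Cam's distance $\Delta$ is the infimum of those $\varepsilon$ for which Markov kernels carry each of two experiments to within total variation $\varepsilon$ of the other, uniformly in the parameter. If $\Delta\to0$, all decision problems with bounded loss have asymptotically the same risks.

### Previous work

*Local theory.* Cohen et al. [8] proved LAN for smooth parametric families with a singularity at frequency zero. Later work covers high-frequency sampling [2], an unknown mean [19] and random fields [18]. These results are local and finite-dimensional.

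*Global theory.* Golubev, Nussbaum and Zhou [10], building on [11], proved $\Delta(\mathcal E_n,\mathcal G_n)\to0$ for densities bounded away from zero that lie in both a Sobolev ball of order $\beta>1/2$ and a ball of the Besov space $B^\beta_{6,6}$. They left the construction of explicit kernels open. The extension to locally stationary series in [5] also needs covariance eigenvalues bounded away from $0$ and $\infty$. Both results therefore exclude long memory and antipersistence. In [17] the noise is fractional, but the unknown is a regression function.

*Unknown pole.* Giraitis, Hidalgo and Robinson [9] proved that a Whittle estimator of the pole is $n$-consistent. Hidalgo [12] recorded its limit law as an open problem and obtained a normal limit for a slower, semiparametric estimator. Chung [7] proposed a limit law for a conditional least squares estimator, without a consistency proof (see [1]). A Cauchy limit for a modified Whittle estimator is reported in [15]. I know of no previous determination of the limit experiment, the limit law of the exact maximum likelihood estimator, or the efficiency bound.

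### Known singular frequencies

Fix a finite nonempty set $S\subset[0,\pi]$. Put $\rho(x)=\operatorname{dist}(x,S)/\pi$ and $w_\alpha(x)=\prod_{s\in S}|x-s|^{-\alpha_s}$. For $0<\delta<1/4$, define
$$[u]_\delta=\sup_{x\notin S}\rho(x)^\delta|u(x)|+\Big(\int_0^\pi\!\!\int_0^\pi\frac{|u(x)-u(y)|^2}{|x-y|^{2-2\delta}}\,dx\,dy\Big)^{1/2}.$$
Call $\mathcal F$ *admissible* if there are $M,\eta,\kappa>0$ and exponents $\alpha(f)\in[-M,1-\eta]^S$ such that, for every such $\delta$ and all $f,g\in\mathcal F$,
$$C_\delta^{-1}\rho^{\delta}\le f/w_{\alpha(f)}\le C_\delta\,\rho^{-\delta},\tag{H1}$$
$$[\log(f/g)]_\delta\le C_\delta\,\|\log(f/g)\|_2^{\kappa}.\tag{H2}$$
Let $q_0(z)=1-z$, $q_\pi(z)=1+z$, and $q_s(z)=1-2z\cos s+z^2$ for $0<s<\pi$.

**Theorem 1.**

**(a)** For every admissible class there are $c,C>0$ such that
$$\Delta(\mathcal E_n,\mathcal S_n)+\Delta(\mathcal S_n,\mathcal G_n)\le Cn^{-c}.$$

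**(b)** Let $\beta>1/2$, $M>0$ and $0<\eta<1/2$. The class of all
$$f(x)=\exp\Big(\sum_{k\ge0}h_k\cos kx\Big)\prod_{s\in S}|q_s(e^{ix})|^{-2d_s},$$
with $-M\le d_s\le\frac12-\eta$ and $\sum(1+k)^{2\beta}h_k^2\le M$, is admissible. For $\beta=1/2$, $\Delta(\mathcal E_n,\mathcal G_n)$ does not tend to zero.

**(c)** An identifiable parametric family with nonsingular Fisher information that satisfies Assumption 3.1 of [8] is admissible on each compact convex parameter set.

For $S=\{0\}$, part (b) says that the semiparametric long-memory model is equivalent to the linear sequence model
$$y_0=h_0+\sqrt{2/n}\,\xi_0,\qquad y_k=\frac{2d}{k}+h_k+\frac{2}{\sqrt n}\,\xi_k\quad(k\ge1),$$
with independent standard normal $\xi_k$. Noninvertible series are included. Even for short memory, (b) removes the Besov condition of [10], and the proof constructs the kernels. Part (c) covers fractional Gaussian noise, and hence sampled fractional Brownian motion.

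### An unknown pole

Let $\vartheta=(\omega,\theta)$, with $\theta=(d,\tau)$, range over a compact convex set $\Theta\subset(0,\pi)\times(0,\frac12)\times\mathbb R^p$ with nonempty interior. Let
$$f_\vartheta(x)=|2\cos x-2\cos\omega|^{-2d}e^{h_\tau(x)}.$$
We assume that $h_\tau(x)$ is even and periodic in $x$, is $C^2$ in $(\tau,x)$, and satisfies $\|h_\tau-h_{\tau'}\|_2\ge c|\tau-\tau'|$. This covers regularly parametrized Gegenbauer ARMA models. Write $P^n_\vartheta$ for the law of $X$. Put $\psi=\nabla_\theta\log f_\vartheta$ and $\mathcal I=\frac12\int\psi\psi^\top dm$. This matrix is nonsingular, because the $\tau$-components of $\psi$ are bounded and linearly independent while the $d$-component is unbounded.

For complex $\varphi\in C_c^\infty(0,1)$, let $\hat\varphi(y)=\int\varphi(t)e^{ity}dt$. For $u\in\mathbb R$, let $Q_u$ be the law of the real centred Gaussian process $\xi(\varphi)$ with covariance
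$$\langle\varphi_1,\varphi_2\rangle_u=\operatorname{Re}\int_{\mathbb R}\hat\varphi_1(y)\overline{\hat\varphi_2(y)}\,|y-u|^{-2d}dy.$$
Equivalently, one observes on $(0,1)$ a complex fractional Gaussian noise of Hurst index $d+\frac12$, multiplied by $e^{iut}$.

**Theorem 2.** Let $\vartheta$ be an interior point of $\Theta$.

**(a)** The measures $Q_u$ are mutually equivalent. The process $Z_d(u)=dQ_u/dQ_0$ has a continuous version which, $Q_0$-almost surely, has a unique maximizer $\hat u$ and a well-defined barycentre $\tilde u=\int uZ_d(u)du\big/\int Z_d(u)du$. Their laws depend only on $d$.

**(b)** Under $P^n_\vartheta$, in the sense of finite-dimensional distributions,
$$\frac{dP^n_{\omega+u/n,\ \theta+t/\sqrt n}}{dP^n_{\omega,\theta}}\ \Longrightarrow\ Z_d(u)\exp\big(t^\top\mathcal N-\tfrac12t^\top\mathcal It\big),$$
where $\mathcal N\sim N(0,\mathcal I)$ is independent of $Z_d$.

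**(c)** The maximum likelihood estimator over $\Theta$ satisfies
$$\big(n(\hat\omega_n-\omega),\ \sqrt n(\hat\theta_n-\theta)\big)\Longrightarrow(\hat u,\ \mathcal I^{-1}\mathcal N).$$
The posterior mean $(\tilde\omega_n,\tilde\theta_n)$ under the uniform prior satisfies the same with $\tilde u$ in place of $\hat u$. All moments converge to finite limits, locally uniformly in $\vartheta$.

**(d)** Every sequence of estimators $\omega_n^*$ satisfies
$$\lim_{r\downarrow0}\ \liminf_{n\to\infty}\ \sup_{|\vartheta'-\vartheta|\le r}n^2E_{\vartheta'}(\omega_n^*-\omega')^2\ \ge\ E\tilde u^2,$$
with equality for $\tilde\omega_n$.

**(e)** For $\mathcal F=\{f_{\vartheta'}:\vartheta'\in\Theta\}$, we have $\liminf_n\Delta(\mathcal E_n,\mathcal G_n)>0$.

Theorem 2 concerns the exact Gaussian likelihood and a pole in $(0,\pi)$. It makes no claim about the Whittle estimator of [9].

## 2. Tools

Constants $c,C>0$ may change from line to line and are uniform over the parameter sets. Throughout, $n$ is large. A quantity is *small* if it is $O(n^{-c})$. The operator, Hilbert–Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_{HS}$ and $\|\cdot\|_{\rm tr}$. The Hellinger distance $H$ dominates total variation, and $H^2$ is subadditive over products. We use the standard bound
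$$TV\big(N(0,\Sigma),N(0,\Sigma')\big)\le C\|\Sigma^{-1/2}\Sigma'\Sigma^{-1/2}-I\|_{HS}.\tag{1}$$
For $a\in\mathbb R^n$ put $p_a(x)=\sum_{t=1}^na_te^{itx}$. Then $a^\top\Sigma_n(f)a=\int|p_a|^2f\,dm$.

A periodic weight $W$ is *doubling* if $\int_{2J}W\le C\int_JW$ for all intervals $J$. Put $W^\sharp(x)=n\int_{|y-x|\le1/n}W(y)dy$. Mastroianni and Totik [14] proved that trigonometric polynomials $p$ of degree at most $n$ satisfy
$$\int_{-\pi}^\pi|p|^2W\asymp\int_{-\pi}^\pi|p|^2W^\sharp,\qquad\int_{-\pi}^\pi|p'|^2W\le Cn^2\int_{-\pi}^\pi|p|^2W,\tag{2}$$
with constants depending only on the doubling constant. The even periodic extensions of the $w_\alpha$ are uniformly doubling when the exponents lie in a compact subset of $(-\infty,1)$.

Sections 3 and 4 treat local experiments. Fix $a>0$, put $\varepsilon=n^{-a}$, and let $f_0$ satisfy (H1). The local parameter set consists of all $f=f_0e^u$ with
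$$\|u\|_\infty\le\varepsilon,\qquad\int_0^\pi\!\!\int_0^\pi\frac{|u(x)-u(y)|^2}{(|x-y|+1/n)^2}\,dx\,dy\le\varepsilon^2.\tag{3}$$
The exponent $a$ may be arbitrarily small. This will let us localize with a crude estimator, without splitting the dependent sample.

## 3. From the time series to independent observations

**Proposition 3.** On the set (3), $\Delta(\mathcal E_n,\mathcal S_n)$ is small, uniformly in $f_0$.

The cosine coefficients of $X$ remain correlated near a singularity. We show that their normalized covariance matrix almost commutes with the perturbation, so that one symmetric orthogonalization works for all $u$.

*Proof.* Fix $\delta<\min(\eta,1/4)$, to be chosen below. Write $U\lesssim V$ for $U\le C_\delta n^{C\delta}V$, where the $C$ in the exponent does not depend on $\delta$. Assume first that every $\alpha_s$ lies in $[-1-\delta,1-\delta]$.

**Step 1: weights.** The vectors $c_j=\big(\sqrt{2/n}\cos((t-\frac12)x_j)\big)_{t\le n}$ form an orthonormal basis of $\mathbb R^n$. Put $e_j=p_{c_j}$. Summing geometric series gives
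$$|e_j(x)|^2\le Cn(1+|i-j|)^{-2}\qquad(x\in I_i).\tag{4}$$
Put
$$\sigma_j=\exp\overline{(\log f_0)}_j,\qquad g_j=\prod_s(|x_j-s|+1/n)^{-\alpha_s},\qquad r_j=1+n\rho(x_j).$$
By (H1) with $\delta/2$, we have $g_j\lesssim\sigma_j\lesssim g_j$ and $n\int_{I_j}f_0\lesssim g_j$. Also $\sup_{I_j}f_0\lesssim g_j$, except for the $O(1)$ cells within distance $1/n$ of $S$. We claim that
$$\frac{g_i/g_j}{(1+|i-j|)^2}\lesssim k_{ij}^2,\qquad k_{ij}:=\frac1{1+|i-j|}+\frac1{\sqrt{r_ir_j}}.\tag{5}$$
Fix $c_0>0$, small relative to the gaps of $S$. If $|x_i-x_j|\ge c_0$, then (5) follows from $g_i\lesssim n/r_i$ and $1/g_j\lesssim n/r_j$. Otherwise $g_i/g_j\asymp(r_j/r_i)^{\alpha_s}$ for a single $s$. Since $|r_i-r_j|\le|i-j|$, this gives
$$g_i/g_j\lesssim\frac{r_i}{r_j}+\frac{r_j}{r_i}\le2+\frac{|i-j|^2}{r_ir_j},$$
and (5) follows again. Because $\sum1/r_j\le C\log n$, the symmetric matrix $(k_{ij})$ has norm $O(\log n)$.

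**Step 2: conditioning.** Regard the complex functions in $L^2(f_0\,dm)$ as a real Hilbert space. Define $Jb=\sum_jb_je_j/\sqrt{\sigma_j}$ and $G=J^*J$. By (4) and (5),
$$\sigma_j^{-1}\int_{I_i}|e_j|^2f_0\,dm\lesssim k_{ij}^2.\tag{6}$$
The triangle inequality on each cell gives $\|Jb\|^2\lesssim\sum_i(\sum_jk_{ij}|b_j|)^2$. Hence $\|G\|\lesssim1$.

Let $g$ be the step function with values $g_j$. Apply (2) to $w_\alpha\rho^\delta$, and then Cauchy–Schwarz, to obtain
$$\Sigma_n(f_0)\gtrsim\Sigma_n(g)\ge\Sigma_n(1/g)^{-1}.$$
Bound (6) also holds with $(f_0,\sigma_j)$ replaced by $(1/g,1/\sigma_j)$. The same argument therefore gives $\|G^{-1}\|\lesssim1$.

**Step 3: commutation.** Let $D=\operatorname{diag}(e^{\bar u_j})$. Then
$$\|e^uJ-JD\|_{HS}^2\le C\sum_{i,j}\sigma_j^{-1}\int_{I_i}|u-\bar u_j|^2|e_j|^2f_0\,dm.$$
By (6), the exceptional cells $I_i$ contribute $\lesssim\varepsilon^2$. By Jensen's inequality, the other cells contribute
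$$\lesssim\sum_{i,j}k_{ij}^2\,n^2\int_{I_i}\int_{I_j}|u(x)-u(y)|^2dx\,dy\le C\varepsilon^2+C\varepsilon^2\Big(\sum_j\frac1{r_j}\Big)^2\lesssim\varepsilon^2.$$
Under $f_0e^u$, the vector $V=(c_j^\top X/\sqrt{\sigma_j})_j$ has covariance $G_u=J^*e^uJ$. The preceding bounds give $\|G_u-GD\|_{HS}\lesssim\varepsilon$. Since $G_u$ is symmetric, the commutator satisfies $\|[G,D]\|_{HS}\lesssim\varepsilon$. Computing in an eigenbasis of $G$ shows that
$$\|[G^{1/2},D]\|_{HS}\le\|G^{-1}\|^{1/2}\|[G,D]\|_{HS}\lesssim\varepsilon.$$
Thus
$$G^{-1/2}G_uG^{-1/2}-D=G^{-1/2}(G_u-GD)G^{-1/2}+[G^{1/2},D]G^{-1/2}$$
has Hilbert–Schmidt norm $\lesssim\varepsilon$. Choose $\delta$ so that this is small. By (1), the invertible linear map
$$X\longmapsto\operatorname{diag}(\sqrt{\sigma_j})\,G^{-1/2}V$$
carries $\mathcal E_n$ to $\mathcal S_n$ with small error.

**Step 4: general exponents.** Choose integers $k_s\ge0$ with $\alpha_s+2k_s\in[-1-\delta,1-\delta]$. Let $q=\prod q_s^{k_s}$, of bounded degree $r$, and let $f_1=f_0/|q(e^{ix})|^2$. Take $n+r$ observations with spectral density $f_1e^u$. Filtering by $q$ gives $n$ observations with density $f_0e^u$. Deleting the last $r$ gives $n$ observations with density $f_1e^u$.

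Each of these linear surjections changes the experiment by $O(\varepsilon)$ in $\Delta$. To see this, whiten at $u=0$ and rotate, so that the surjection amounts to keeping the first $n$ coordinates. All the covariances are now within $2\varepsilon$ of $I$ in operator norm. Replacing the last $r$ coordinates by independent standard normals changes a covariance by a matrix of rank at most $2r$ and norm $O(\varepsilon)$, so (1) applies.

Steps 1–3 apply to $f_1$. The local experiments $\mathcal S_n$ at $f_0$ and $f_1$ differ only by known scale factors. ∎

## 4. From independent observations to white noise

**Proposition 4.** On the set (3), $\Delta(\mathcal S_n,\mathcal G_n)$ is small, uniformly in $f_0$.

The proof uses dyadic quantile transforms in the spirit of [3, 6], and the two-sample argument of [16].

*Proof.* **Step 1: reductions.** Remove the known $f_0$ from both experiments. By (3), $u$ is within $C\varepsilon/\sqrt n$ in $L^2$ of the step function with values $\bar u_j$. Moreover,
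$$\sum_{i,j}\frac{(\bar u_i-\bar u_j)^2}{(1+|i-j|)^2}\le C\varepsilon^2.\tag{7}$$
At a cost $O(\varepsilon)$, we may therefore replace $u$ by that step function, replace $\bar u_{2j-1}$ by $\bar u_{2j}$, and replace $\bar u_n$ by $0$ if $n$ is odd.

Put $v=(\bar u_{2j})_{j\le n/2}$. By sufficiency, the experiments become $\mathsf P_v\otimes\mathsf P_v$ and $\mathsf N_v\otimes\mathsf N_v$. Here $\mathsf N_v=N(v,2I)$, and $\mathsf P_v$ is the law of independent gamma variables with shape $1/2$ and scales $e^{v_j}$.

Split the index set into $O(\log n)$ intervals, called *roots*, whose lengths are powers of two. For a dyadic subinterval $B$ of a root, with $|B|\ge2$, let $\theta_B$ be the mean of $v$ on the left half of $B$ minus its mean on the right half. A pair of indices lies in opposite halves of at most one $B$. Hence Jensen's inequality and (7) give
$$\sum_B\theta_B^2\le C\varepsilon^2,\qquad|\text{mean of }v\text{ on each root}|\le\varepsilon.\tag{8}$$
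Put $L=\log^2n$. In Steps 2–4 we compare $\mathsf P_v$ with $\mathsf N_v$ for all $v$ that satisfy (8) and
$$|\theta_B|\le2L|B|^{-1/2}\quad\text{for all }B.\tag{9}$$

**Step 2: sums and ratios.** Let $T_\pm$ be independent gamma variables with shape $k\ge1/2$ and log-scales $\lambda\pm\theta/2$. Then $R=\log(T_+/T_-)=\theta+R^0$, where $R^0$ has density proportional to $\cosh(r/2)^{-2k}$ and $E(R^0)^2\le C/k$. Given $R$, the sum $T_++T_-$ is gamma with shape $2k$ and log-scale $\lambda+\zeta$, where
$$\zeta=\log\frac{\cosh(R/2)}{\cosh(R^0/2)},\qquad|\zeta|\le|\theta|(|R^0|+|\theta|).$$
Replacing $\zeta$ by $0$ makes the sum independent of $R$. The cost in $H^2$ is at most $CkE\zeta^2\le C(\theta^2+k\theta^4)$.

Apply this level by level, starting from the finest, with $k=|B|/4$. By (8) and (9), each level costs $O(L\varepsilon)$ in total variation. Up to a small error, $\mathsf P_v$ is thus equivalent to independent observations of the ratios $\theta_B+R^0_B$ and of one gamma sum per root.

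Similarly, $\mathsf N_v$ is exactly equivalent to independent observations $N(\theta_B,2/k)$ and one Gaussian mean per root.

**Step 3: the ratios.** Put $\mu=\sqrt{k/2}\,\theta$. The variable $\sqrt{k/2}\,R^0$ has density proportional to $e^{-V}$, where $V(y)=2k\log\cosh(y/\sqrt{2k})$. Let $y=y(z)$ be the increasing map that carries $N(0,1)$ to this law. We claim that
$$|y-z|\le C(1+z^2)/\sqrt k,\qquad|z|\le|y|+C.\tag{10}$$
Put $t=\operatorname{sgn}(y)\sqrt{2V(y)}$, so that $|t|\le|y|$. Then $y=\sqrt{2k}\,g(t/\sqrt{2k})$, where $g(0)=0$ and $g'(s)=|s|(1-e^{-s^2})^{-1/2}$. The function $(\log g')'$ is bounded, and $|g(s)-s|\le Cs^2$.

The density of $t$ is proportional to $e^{-t^2/2}g'(t/\sqrt{2k})$. It therefore lies between $N(-C/\sqrt k,1)$ and $N(C/\sqrt k,1)$ in the likelihood ratio order. Comparing quantiles gives $|t-z|\le C/\sqrt k$. Also $|y-t|\le Ct^2/\sqrt k$. This proves (10).

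As functions of $z$, the two log-likelihood ratios against $\mu=0$ are $\ell_1=V(y)-V(y-\mu)$ and $\ell_2=\mu z-\mu^2/2$. Since $|V'(y)-y|\le Cy^2/\sqrt k$,
$$|\ell_1-\ell_2|\le C|\theta|(1+\mu^2+z^4).$$
By (10), $Ez^8\le C(1+\mu^8)$ under either alternative. By (9), $|\mu|\le L$. Thus
$$H^2\le E_0\big[(e^{\ell_1}+e^{\ell_2})(\ell_1-\ell_2)^2\big]\le CL^8\theta^2.$$
The sum of these bounds over $B$ is small.

**Step 4: the roots.** For a root of length $\ell$ and mean $\lambda$, we compare $\lambda+\log(2T/\ell)$ with $N(\lambda,2/\ell)$, where $T$ is standard gamma with shape $\ell/2$. If $\ell>1/\varepsilon$, Stirling's formula bounds their total variation distance by $C\ell^{-1/2}\le C\sqrt\varepsilon$. If $\ell\le1/\varepsilon$, both laws are within $C\sqrt\ell\,\varepsilon\le C\sqrt\varepsilon$ of their values at $\lambda=0$. In that case the quantile transform at $\lambda=0$ has error $O(\sqrt\varepsilon)$.

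This completes the comparison under (8) and (9).

**Step 5: removing (9).** One copy of either experiment gives $v_j$ plus independent centred subexponential noise; for $\mathsf P_v$, take logarithms and centre them. By Bernstein's inequality, with probability $1-O(1/n)$ every empirical $\theta_B$ has error at most $L|B|^{-1/2}$. On this event, soft thresholding at that level gives
$$|\hat\theta_B-\theta_B|\le\min\big(|\theta_B|,\ 2L|B|^{-1/2}\big).$$
Let $\hat v$ have coefficients $\hat\theta_B$ and zero root means. Then $v-\hat v$ satisfies (8) and (9).

Conditionally on this copy, remove $\hat v$ from the other copy, apply Steps 2–4 in either direction, and restore $\hat v$. This compares $\mathsf P_v\otimes\mathsf P_v$ with $\mathsf P_v\otimes\mathsf N_v$. Exchanging the roles of the copies compares the latter with $\mathsf N_v\otimes\mathsf N_v$. ∎

## 5. Proof of Theorem 1

### Part (a)

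Give $\mathcal F$ the metric $\|\log(f/g)\|_2$. It is bounded, by (H1).

**Step 1: subsets of small diameter.** Suppose that $f,f_0\in\mathcal F$ and that $u=\log(f/f_0)$ satisfies $\|u\|_2\le n^{-b}$. Put $a=\kappa b/2$, and let $\tilde u$ be $u$ truncated at $\pm n^{-a}$. Fix a large $K$, and then $\delta<a/K$. By (H2), $\tilde u$ satisfies (3), and $\tilde u=u$ wherever $\rho\ge n^{-K}$.

The function $f_0e^{\tilde u}$ lies between $f_0$ and $f$. Consequently,
$$\|\Sigma_n(f)-\Sigma_n(f_0e^{\tilde u})\|_{HS}\le Cn^{1-K\eta/2},\qquad n\|u-\tilde u\|_2^2\le Cn^{1-K/2}.$$
Also $\Sigma_n(f)\ge cn^{-M-1}I$, by (2). For large $K$, replacing $u$ by $\tilde u$ therefore has small cost in all three experiments. Propositions 3 and 4 now prove (a) uniformly over subsets of $\mathcal F$ of diameter at most $n^{-b}$, for any fixed $b>0$.

**Step 2: a pilot estimator.** We show that each experiment admits an estimator $\hat f\in\mathcal F$ such that, for some $b\in(0,1)$,
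$$P_f\big(\|\log(\hat f/f)\|_2>n^{-b}\big)\le Cn^{-b}.\tag{11}$$
By (H2), the differences $u=\log(f/g)$ are bounded in every Sobolev space of order less than $1/2$. Let $u_N$ be the cosine partial sum of $u$ with $N$ terms. Sobolev embedding gives
$$\|u-u_N\|_q\le C_qN^{-c_q}\qquad(2\le q<\infty).\tag{12}$$

Fix $f_*\in\mathcal F$. In $\mathcal S_n$ and $\mathcal G_n$ we observe the cell averages of $\log(f/f_*)$ with independent centred errors of bounded variance. Cell averaging changes this function by $O(n^{-1/4})$ in $L^2$. Each cosine coefficient can thus be estimated with root mean square error $O(n^{-1/4})$. Fit an element of $\mathcal F$ to the first $\lceil n^{1/4}\rceil$ estimates by approximate least squares. Then (12) gives (11).

For $\mathcal E_n$, note that $\mathcal F$ is bounded in $L^p$ for some $p\in(1,2)$. Let $q$ be the conjugate exponent. By Hausdorff–Young, the autocovariance sequences $\gamma(f)$ are bounded in $\ell^q$. The unbiased sample autocovariances at lags up to $n/2$ therefore have variance at most
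$$Cn^{-1}\sum_{|j|\le2n}\gamma_j(f)^2\le Cn^{-2/q}.$$
Take $N=\lceil n^{1/(4q)}\rceil$, and fit $\hat f$ to the first $N$ of them in $\ell^1$, with tolerance $1/N$. Outside an event of small probability, $\sum_{k<N}|\gamma_k(\hat f)-\gamma_k(f)|\le3/N$. For $u=\log(\hat f/f)$, we then have
$$c\int\rho^{M+1}u^2dm\le\int(\hat f-f)u\,dm\le C/N+C\|u-u_N\|_q.$$
The right side is small. Since $|u|\le C\rho^{-1/5}$, splitting $\int u^2dm$ at $\rho=n^{-c}$, for a small enough $c$, gives (11).

In both cases the fit can be taken from a finite net, so $\hat f$ is measurable.

**Step 3: randomized localization.** The idea of randomizing a pilot estimator in place of sample splitting comes from [5]. We use random rounding.

Let $T(f)$ be the vector of the first $N=\lceil n^{b/4}\rceil$ cosine coefficients of $\log(f/f_*)$. Partition $\mathbb R^N$ into cubes of side $n^{-b/2}$. Shift the partition by $n^{-b/2}U$, where $U$ is uniform on $\{0,1/n,\dots,(n-1)/n\}^N$ and independent of the data. By (11), $T(\hat f)$ and $T(f)$ lie in different cubes with probability $O(n^{-b/4})$.

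By (12), the preimage in $\mathcal F$ of each cube has small diameter. Step 1 supplies kernels for each nonempty preimage. Apply the kernel belonging to the cube that contains $T(\hat f)$. Outside an event of small probability, it is the kernel of the cube that contains $T(f)$. That cube is independent of the data, so the error bound of Step 1 applies. This proves (a).

### Part (b)

Condition (H1) is immediate. A difference of log-densities has the form $u=\sum_sa_s\log|q_s|+h$, with $h$ bounded in the Sobolev space $H^\beta$.

The $k$th cosine coefficient of $\log|q_s|$ is a fixed nonzero multiple of $\cos(ks)/k$. The sequences $(\cos ks)_{N<k\le2N}$, $s\in S$, are asymptotically orthogonal. Projecting on these frequencies gives, for all large $N$,
$$c|a|N^{-1/2}\le\|u\|_2+CN^{-\beta}.$$
Optimizing over $N$ gives $|a|+\|h\|_2\le C\|u\|_2^{1-1/(2\beta)}$. By interpolation, $\|h\|_{H^{\beta'}}$ is bounded by a constant times a fixed positive power of $\|u\|_2$, where $1/2<\beta'<\beta$. Since $[h]_\delta\le C\|h\|_{H^{\beta'}}$ and $[\log|q_s|]_\delta<\infty$, (H2) follows.

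For $\beta=1/2$ we argue in the spirit of [4]. The densities $1$ and $1+cn^{-1/2}\cos nx$ belong to the class when $c$ is small enough. They have the same matrix $\Sigma_n$. Their laws in $\mathcal G_n$ stay a positive distance apart in total variation.

### Part (c)

Take $S=\{0\}$. The assumption of [8] gives (H1), continuous first derivatives away from $x=0$, and, for every $\gamma>0$,
$$|\nabla_\theta\log f_\theta|\le C_\gamma x^{-\gamma},\qquad|\partial_x\log f_\theta|\le C_\gamma x^{-1-\gamma}.$$
Let $u=\log(f_\theta/f_{\theta'})$. For $x<y$, these bounds imply
$$|u(x)-u(y)|^2\le Cx^{-2\gamma}|\theta-\theta'|\min\big(1,(y-x)/x\big).$$
Integrating, with $\gamma<\delta$, gives $[u]_\delta\le C_\delta|\theta-\theta'|^{1/2}$. The map $\theta\mapsto\log f_\theta\in L^2$ is an injective $C^1$ immersion. Compactness therefore gives $|\theta-\theta'|\le C\|u\|_2$, and (H2) holds with $\kappa=1/2$. ∎

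## 6. Proof of Theorem 2

From now on $u$ is a real number. Write $z=(u,t)$, $\vartheta_z=(\omega+u/n,\theta+t/\sqrt n)$ and $Z_n(z)=dP^n_{\vartheta_z}/dP^n_\vartheta$.

We use the criterion of Ibragimov and Has'minskii [13, Chapter I, Theorems 10.1 and 10.2]. Suppose that the following hold, locally uniformly in the interior of $\Theta$:

1. $E|Z_n^{1/r}(z)-Z_n^{1/r}(z')|^r\le C_r|z-z'|^r$ for every integer $r\ge2$.
2. $EZ_n^{1/2}(z)\le Ce^{-c|z|}$.
3. The finite-dimensional laws of $Z_n$ converge to those of a field $Z$.

Then $Z$ has a continuous version vanishing at infinity, with a well-defined barycentre, and the rescaled posterior mean converges in law to that barycentre. If $Z$ almost surely has a unique maximizer, the rescaled maximum likelihood estimator converges in law to it. In both cases all moments converge, locally uniformly.

### 6.1 Operators

Let $W$ be $f_\vartheta$ or $f_\vartheta+f_{\vartheta'}$. These weights are uniformly doubling. We have
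$$f_\vartheta^\sharp(x)\asymp\big(\operatorname{dist}(x,\pm\omega+2\pi\mathbb Z)+1/n\big)^{-2d},\qquad W^\sharp(x)\le C(1+n|x-x'|)W^\sharp(x').\tag{13}$$
Let $\mathcal H=\{p_a:a\in\mathbb R^n\}$, with norm $\|p\|^2=\frac1{2\pi}\int_{-\pi}^\pi|p|^2W$. For an even real function $v$, let $A(v)$ be the symmetric operator on $\mathcal H$ with quadratic form $\int v|p|^2W\,dm$. Under the spectral density $W(1+v)$, the linear form $p_a\mapsto a^\top X$ is a Gaussian vector in $\mathcal H$ with covariance $I+A(v)$.

Start from the elementary inequality $|p(x)|^2\le C\int_{x-1/n}^{x+1/n}(n|p|^2+|p'|^2/n)$. With (2) and (13), it gives
$$|p(x)|^2+n^{-2}|p'(x)|^2\le Cn\|p\|^2/W^\sharp(x),\tag{14}$$
also for complex coefficients. Hence every orthonormal basis $(p_k)$ of $\mathcal H$ satisfies $\sum_k|p_k|^2\le Cn/W^\sharp$.

When $W=f_\vartheta$, put $y=n(x-\omega)$ for $x\in[0,\pi]$, and let $d\lambda=(1+|y|^{-2d})dy$ on this range. It follows that
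$$\|A(v)\|_{\rm tr}\le C\int|v|\,d\lambda,\qquad\|A(v)\|_{HS}^2\le\sum_k\|vp_k\|^2\le C\int v^2d\lambda.\tag{15}$$

### 6.2 Condition 1

Take $W=f_\vartheta$. The derivative of the covariance in $\theta_i$ is $A(\psi_i)$. By (15), its Hilbert–Schmidt norm is $O(\sqrt n)$.

The function $\partial_\omega f_\vartheta$ is not integrable, so we change variables before differentiating in $\omega$. Let $\chi$ be a smooth cutoff, equal to $1$ for $|y|\le1$ and to $0$ for $|y|\ge2$, with $|\partial_x\chi|\le Cn$. In $\int|p|^2f_{\omega+s,\theta}\,dm$, substitute $x+s\chi(x)$ for $x$. The singularity no longer moves with $s$, and the derivative at $s=0$ is
$$\int\big(2\chi\operatorname{Re}(p'\bar p)+b|p|^2\big)W\,dm,\qquad b=\chi'+\frac{2d(1-\chi)}{x-\omega}+O(1).$$
Since $|b|\le Cn/(1+|y|)$, (15) gives $\|A(b)\|_{HS}\le Cn$. The map $p\mapsto p'$ has operator norm $O(n)$, by (2). The map $p\mapsto\chi p$ has Hilbert–Schmidt norm $O(1)$, by (15). So the whole derivative has Hilbert–Schmidt norm $O(n)$.

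At every point of $\Theta$, the score in any unit direction of $z$ therefore has the form $\frac12(\xi^\top B\xi-\operatorname{tr}B)$, with $\xi$ standard Gaussian and $\|B\|_{HS}\le C$. All its moments are uniformly bounded. Integrating the derivative of $Z_n^{1/r}$ along a segment and applying Minkowski's inequality proves Condition 1.

### 6.3 Condition 2 and part (e)

Let $f=f_\vartheta$, $g=f_{\vartheta'}$, $W=f+g$, and $\phi=(f-g)/W=\tanh(\frac12\log(f/g))$. The two covariances are $(I\pm A(\phi))/2$. Their Hellinger affinity is
$$\det(I-A(\phi)^2)^{1/4}\le\exp\big(-\tfrac14\|A(\phi)\|_{HS}^2\big).$$
It is thus enough to prove
$$\|A(\phi)\|_{HS}^2\ge cn\|\phi\|_2^2-C,\tag{16}$$
$$\|\phi\|_2^2\ge c\big(|\omega-\omega'|+|\theta-\theta'|^2\big).\tag{17}$$

*Proof of (16).* Complexify $\mathcal H$, and extend the cells $I_j$ around the circle. Fix a nonzero $\varphi\ge0$ in $C_c^\infty(0,1)$. The polynomial $\sum_t\varphi(t/n)e^{it(x-x_j)}$ has modulus at least $cn$ for $|x-x_j|\le1/n$. On $I_i$, summation by parts bounds it by $Cn(1+|i-j|)^{-4}$, with $|i-j|$ measured cyclically. Let $b_j$ be this polynomial normalized to have norm one. By (13),
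$$\int_{I_i}|b_j|^2W\le C(1+|i-j|)^{-7}.$$
As in Section 3, it follows that $\|\sum a_jb_j\|\le C|a|$. Hence $\sum_j\langle A(\phi)b_j,b_j\rangle^2\le C\|A(\phi)\|_{HS}^2$.

Let $\varrho$ be the distance on the circle to $\{\pm\omega,\pm\omega'\}$. Since $|\phi|\le1$ and $|\phi'|\le C/\varrho$, we have $|\phi(x')-\phi(x)|\le C\min(1,|x'-x|/\varrho(x))$. For $x\in I_j$, this yields
$$|\langle A(\phi)b_j,b_j\rangle-\phi(x)|\le C\min\big(1,1/(n\varrho(x))\big).$$
The square of the right side has integral $O(1/n)$. Squaring, integrating and summing over $j$ proves (16).

*Proof of (17).* By continuity, compactness and identifiability, we may assume that $\vartheta'$ is close to $\vartheta$. Suppose $\omega<\omega'$. On $(\omega,\omega')$,
$$(\log(f/g))'=-\frac{2d}{x-\omega}-\frac{2d'}{\omega'-x}+O(1)\le-\frac c{\omega'-\omega}.$$
So $|\phi|\ge c$ on at least half of this interval. By symmetry, $\|\phi\|_2^2\ge c|\omega-\omega'|$ in all cases.

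Now delete a neighbourhood of $\omega$ of fixed radius, chosen so that the Gram matrix of $\psi$ on the complement remains uniformly nonsingular. On that complement,
$$\phi=\tfrac12(\theta-\theta')^\top\psi+O(|\omega-\omega'|+|\theta-\theta'|^2).$$
Thus $\|\phi\|_2\ge c|\theta-\theta'|-C|\omega-\omega'|$. The two lower bounds give (17), and Condition 2 follows.

*Proof of (e).* Compare $(\omega,\theta)$ with $(\omega+u/n,\theta)$, where $0<u\le1$. In $\mathcal E_n$, their total variation distance is at most $Cu$, by Condition 1. In $\mathcal G_n$, it is at least $c\sqrt u$, by (17) and $|\log(f/g)|\ge2|\phi|$. Kernels contract total variation, so $2\Delta\ge c\sqrt u-Cu$. This is positive for a sufficiently small fixed $u$.

### 6.4 Condition 3

We allow the true parameter to depend on $n$ and converge to an interior point. This gives local uniformity; we suppress the dependence in the notation.

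Take $W=f_\vartheta$, fix $z$, and put $v_n=f_{\vartheta_z}/f_\vartheta-1$. By (2) and (13), locally uniformly in $z$,
$$cI\le I+A(v_n)\le CI.\tag{18}$$
Write
$$v_n=n^{-1/2}t^\top\psi\,1_{|y|>1}+r_n,\qquad A(v_n)=B_n(t)+A(r_n).$$

**The regular part.** The operator $B_n(t)$ is linear in $t$. We claim that
$$\|B_n(t)\|\to0,\qquad\|B_n(t)\|_{HS}^2\to2t^\top\mathcal It.\tag{19}$$
The first assertion holds because $|\psi|\le C\log n$ for $|y|>1$.

For the second, Szegő's theorem says that $n^{-1}\log\det\Sigma_n(f)$ decreases to $\int\log f\,dm$. Apply it to $f_\vartheta(1+sv)$, with $v$ fixed and bounded and $s$ near zero. By Dini's theorem the convergence is uniform in $\vartheta$. Hence
$$n^{-1}\log\det(I+sA(v))\to\int\log(1+sv)\,dm.$$
These functions of $s$ are analytic and uniformly bounded near $0$. By Vitali's theorem their Taylor coefficients converge, so $n^{-1}\|A(v)\|_{HS}^2\to\|v\|_2^2$. Finally, (15) gives
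$$\|B_n(t)-n^{-1/2}A(v)\|_{HS}^2\le C\|t^\top\psi-v\|_2^2+o(1).$$
Approximating $t^\top\psi$ in $L^2$ by bounded functions proves (19).

**Rescaling at the pole.** Put
$$c_n^2=\pi^{-1}n^{2d-1}(2\sin\omega)^{-2d}e^{h_\tau(\omega)},\qquad F_p(y)=c_n\,p(\omega+y/n).$$
Then $\int|p|^2f_{\vartheta_z}dm=\int|F_p|^2\nu_{n,z}\,dy$, where $\nu_{n,z}(y)\to|y-u|^{-2d}$. Moreover $\nu_{n,z}\le C(1+|y-u|^{-2d_+})$, where $d_+<1/2$ is the largest value of $d$ on $\Theta$. By (13) and (14),
$$|F_p(y)|+|F_p'(y)|\le C(1+|y|)^{1/2}\|p\|\qquad(y\in\mathbb R).\tag{20}$$

For complex $\varphi\in C_c^\infty(0,1)$, define an element of $\mathcal H$ by
$$p^\varphi(x)=\frac1{nc_n}\sum_{j=1}^n2\operatorname{Re}\big(\varphi(j/n)e^{-ij\omega}\big)e^{ijx}.$$
For $x\in[0,\pi]$, the number $x+\omega$ stays away from $2\pi\mathbb Z$. Riemann sums and summation by parts therefore give $F_{p^\varphi}\to\hat\varphi$ pointwise, with $|F_{p^\varphi}(y)|\le C_\varphi(1+|y|)^{-2}$ on this range. By dominated convergence, the covariances under $\vartheta_z$ of the observations indexed by the $p^\varphi$ converge to $\langle\cdot,\cdot\rangle_u$.

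Choose $\varphi_1,\varphi_2,\ldots\in C_c^\infty(0,1)$ forming a complete orthonormal system for $\langle\cdot,\cdot\rangle_0$. Let $\Pi_k$ be the orthogonal projection of $\mathcal H$ onto the span of $p^{\varphi_1},\dots,p^{\varphi_k}$, and let $\Pi_k^\perp=I-\Pi_k$. We claim that, for each $R$,
$$\lim_{k\to\infty}\limsup_{n\to\infty}\ \sup\big\{|F_p(y)|:\ |y|\le R,\ \|p\|\le1,\ \Pi_kp=0\big\}=0.\tag{21}$$

Suppose not, and take a violating sequence with $k,n\to\infty$. By (20), a subsequence of the $F_p$ converges locally uniformly, and as tempered distributions, to some $F\ne0$. This $F$ is the Fourier transform of a distribution supported in $[0,1]$. It lies in $L^2(|y|^{-2d}dy)$, by Fatou's lemma. It is orthogonal to every $\hat\varphi_j$ for the real inner product, by dominated convergence.

On the other hand, $F$ lies in the closure of $\{\hat\varphi:\varphi\in C_c^\infty(0,1)\}$. Indeed, $e^{i(1-s)y/2}F(sy)$ converges to $F$ in the weighted norm as $s\uparrow1$, and is the transform of a distribution compactly supported in $(0,1)$. Mollifying that distribution multiplies its transform by uniformly bounded functions that tend to $1$. Hence $F=0$, a contradiction. This proves (21).

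**The singular part.** Let $R>2|u|+1$. For $|y|>R$, Taylor's formula gives $|r_n|\le C(|y|^{-1}+n^{-1}\log^2n)$. By (15),
$$\|A(r_n1_{|y|>R})\|_{HS}^2\le C/R+o(1).$$
Put $T_n=A(r_n1_{|y|\le R})$. The integrals of $|r_n|$ over $[-R,R]$ against $d\lambda$ and against $\nu_{n,0}\,dy$ are bounded in $n$. Thus $\|T_n\|_{\rm tr}\le C_R$. By (20), $\|T_n\Pi_k^\perp\|$ is at most $C_R$ times the supremum in (21). Since $\|T_n\Pi_k^\perp\|_{HS}^2\le\|T_n\|_{\rm tr}\|T_n\Pi_k^\perp\|$ and $R$ is arbitrary,
$$\lim_k\limsup_n\|A(r_n)\Pi_k^\perp\|_{HS}=0.$$
Also $\|B_n(t)\Pi_k\|_{HS}\to0$ for fixed $k$, by (19). Therefore
$$\lim_k\limsup_n\big\|A(v_n)-\Pi_kA(v_n)\Pi_k-\Pi_k^\perp B_n(t)\Pi_k^\perp\big\|_{HS}=0.\tag{22}$$

**The likelihood.** By (1), (18) and (22), $Z_n(z)$ is approximated in $L^1$, in the same iterated limit, by the likelihood ratio of the block diagonal covariance. This ratio is a product of two independent factors.

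The first factor converges in law to the likelihood ratio $Z^{(k)}(u)$ of $(\xi(\varphi_j))_{j\le k}$ under $Q_u$ against $Q_0$.

With $B=\Pi_k^\perp B_n(t)\Pi_k^\perp$ and $\zeta$ standard Gaussian, the logarithm of the second factor is
$$\tfrac12(\zeta^\top B\zeta-\operatorname{tr}B)-\tfrac14\operatorname{tr}B^2+o_P(1).$$
By (19) and Lyapunov's theorem, it converges to $t^\top\mathcal N-\frac12t^\top\mathcal It$. Both convergences hold jointly for finitely many $z$.

Let $\Gamma_u=(\langle\varphi_i,\varphi_j\rangle_u)_{i,j\ge1}$, so that $\Gamma_0=I$. Passing to the limit in (18) shows that the norms defined by $\langle\cdot,\cdot\rangle_u$ are all equivalent. In particular, the coordinates $\xi_j=\xi(\varphi_j)$ determine the process under every $Q_u$. Passing to the limit in the derivative bound of Section 6.2 as well, we obtain, locally uniformly,
$$cI\le\Gamma_u\le CI,\qquad\|\Gamma_u-\Gamma_{u'}\|_{HS}\le C|u-u'|.\tag{23}$$
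By the Feldman–Hájek theorem, $Q_u$ is equivalent to $Q_0$. Martingale convergence gives $Z^{(k)}(u)\to Z_d(u)$ in $L^1$. This proves Condition 3 and part (b).

### 6.5 Uniqueness of the maximizer

Put $M_u=\Gamma_u^{-1}-I$. The Gaussian density formula gives
$$\log Z_d(u)=-\tfrac12\sum_{i,j}(M_u)_{ij}(\xi_i\xi_j-\delta_{ij})+\tfrac12\log{\det}_2(I+M_u),$$
where $\det_2$ is the regularized determinant. Let $\eta_j(u)=\sum_i(M_u)_{ji}\xi_i$. By (23) and Kolmogorov's criterion, each $\eta_j$ has a version that is locally Hölder of order $3/4$. Likewise, $\log Z_d(u)$ is a quadratic polynomial in $\xi_j$ whose coefficients are continuous in $u$ and independent of $\xi_j$. Its derivative in $\xi_j$ is $-\eta_j(u)$.

Let $J_1,J_2$ be disjoint compact intervals, and let $m_i=\max_{J_i}\log Z_d$. Given the other coordinates, $m_i$ is locally Lipschitz in $\xi_j$. Where it is differentiable, its derivative equals $-\eta_j(u_i)$ for every maximizer $u_i\in J_i$. Two locally Lipschitz functions have the same derivative almost everywhere on the set where they agree. Hence, almost surely on $\{m_1=m_2\}$, there is a pair $(u_1,u_2)\in J_1\times J_2$ with
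$$\eta_j(u_1)=\eta_j(u_2)\quad\text{for all }j.\tag{24}$$

We show that (24) has probability zero. For $u_1\ne u_2$, the form $\langle\cdot,\cdot\rangle_{u_1}-\langle\cdot,\cdot\rangle_{u_2}$ is the real part of a form with kernel proportional to
$$|s-t|^{2d-1}\big(e^{iu_1(s-t)}-e^{iu_2(s-t)}\big).$$
This kernel is continuous. Its section at $t$ is smooth except at $s=t$, where it is not differentiable. The sections are therefore linearly independent, and $\Gamma_{u_1}-\Gamma_{u_2}$ has infinite rank. So does $M_{u_1}-M_{u_2}$.

Near each point of $J_1\times J_2$, some three of the differences $\eta_j(u_1)-\eta_j(u_2)$ thus form a Gaussian vector with uniformly bounded density. Cover such a neighbourhood by a grid of mesh $\epsilon$. If this vector has a zero and has Hölder constant at most $K$, then its norm at one of the $O(\epsilon^{-2})$ grid points is at most $CK\epsilon^{3/4}$. That event has probability $O(K^3\epsilon^{1/4})$. Let $\epsilon\to0$, and then $K\to\infty$.

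It follows that $P(m_1=m_2)=0$. Taking all pairs of intervals with rational endpoints shows that the maximizer of $Z_d$ is almost surely unique.

### 6.6 Conclusion

The limit field in (b) has the unique maximizer $(\hat u,\mathcal I^{-1}\mathcal N)$ and the barycentre $(\tilde u,\mathcal I^{-1}\mathcal N)$. The Ibragimov–Has'minskii criterion now gives (a) and (c). Since the risks converge locally uniformly, $E\tilde u^2$ is continuous in $d$.

For (d), apply (c) with $\Theta$ replaced by the closed ball of radius $r$ about $\vartheta$. The maximal risk of any estimator on this ball is at least the average risk of the posterior mean for the uniform prior on the ball. By Fatou's lemma, its lower limit is at least the average of $E\tilde u^2$ over the ball. Letting $r\to0$ gives the lower bound. The locally uniform convergence in (c) shows that $\tilde\omega_n$ attains it. ∎
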